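# Lieb-Schultz-Mattis type theorems for two-dimensional quantum spin systems with no parity condition on the system size

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a translation invariant quantum spin system on a two-dimensional torus of bounded aspect ratio, with a nontrivial projective representation of an on-site symmetry group in each unit cell. We prove that it cannot have a unique ground state with a gap that survives as the torus grows. The group is arbitrary: it may be finite, and it may contain antiunitary elements. No arithmetic condition is placed on the side lengths. In particular the theorem covers the $L\times L$ torus with $L$ even, which lies outside the theorem of Hastings even for SO(3) symmetry. We prove the corresponding statement for U(1) symmetry at fractional filling. The proofs take the recent two-dimensional area law as an input, and proceed by cutting the ground state and reassembling it on tori of other sizes.

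## 1 Introduction

Theorems of Lieb-Schultz-Mattis type [LSM] exclude a unique gapped ground state on the basis of symmetry alone. For spin chains the general statement is known. Ogata, Tachikawa, and Tasaki [OTT], following [CGW, OT], proved that a nontrivial projective representation per site is incompatible with a translation invariant unique gapped ground state; see also [KS]. They asked whether the analogous statements in higher dimensions, proposed in [WPVZ, PWJZ] and elsewhere, can be proved.

The rigorous results in two dimensions have two limitations.

The first is that they need a continuous symmetry. The argument of Oshikawa [O] and the theorems of Hastings [H1], Nachtergaele and Sims [NS2], and Bachmann, Bols, De Roeck, and Fraas [BBDF] all insert a U(1) flux. For discrete symmetry, such as time reversal in a magnet with spin-orbit coupling, there are physical arguments [WPVZ, YO2]; see [ZC] for a recent review.

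The second limitation goes back to [LSM, A]. For spin 1/2, the circumference of the torus must be odd. The theorems are therefore silent about the most common geometry, the square torus with an even side. Yao and Oshikawa [YO1] avoid the condition by changing the boundary condition. Tada [T] argues for its removal in the U(1) case by threading a uniform magnetic field, which requires stability of the many-body spectrum under that field.

In the present work we remove both limitations. Apart from standard tools we use one external result, the two-dimensional area law of the preprint [OAI], which is stated as Theorem 5 below.

**Examples.** Consider spins of magnitude $S$ on the $L\times L$ square lattice with periodic boundary conditions and a fixed translation invariant interaction of finite range. Let $E_0\le E_1$ be the two lowest energies, counted with multiplicity.

**Corollary 1.** *Let $S$ be a half-odd integer. If the interaction is invariant under time reversal, or under the $\pi$-rotations about the three spin axes, then $E_1-E_0\to0$ as $L\to\infty$.*

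For odd $L$ the ground state is exactly degenerate, so the content of the corollary lies in even $L$. There it is, to our knowledge, new even for general SO(3) invariant interactions. It holds equally on the triangular and kagome lattices.

**Corollary 2.** *Let the interaction conserve the total $S^{(3)}$. Suppose that for infinitely many $L$ the ground state is unique, has a gap bounded below, and has the same magnetization $\bar m$ per site. Then $S-\bar m$ is an integer.*

Flux insertion gives only that $L(S-\bar m)$ is an integer.

## 2 Outline of the argument

**Changing the size of the torus.** Let $c$ be the cohomology class carried by one site. A symmetric pure state on $n$ sites can exist only if $nc=0$. Watanabe, Po, Vishwanath, and Zaletel [WPVZ] proposed that a featureless state can be placed on any large torus, including one with an odd number of sites, which would force $c=0$. We prove a version of this principle from the gap on a single torus.

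Some care is needed. If translations permute anyon types, the ground state can be unique on one torus and degenerate on another. The new size must be chosen with this in mind.

**The four steps.** Suppose that $\Omega$ is a unique gapped ground state on the $L_1\times L_2$ torus.

1. We show that distant regions are almost in a product state, and that certain conditional mutual informations are bounded independently of their scale. The first fact plays the role of the split property in [OTT]. The second says, informally, that a cylinder has a bounded number $N$ of flux sectors.
2. We remove columns and obtain a symmetric pure state $\psi$ on an $m\times L_2$ torus, with $m\equiv1$ modulo $N!$.
3. We show that $\psi$ is the only state on this torus that looks locally like $\Omega$. Given another one, we join several copies of it in a ring and insert a bounded number of columns. This would produce a second ground state on the original torus.
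4. Uniqueness implies that $\psi$ also factorizes in the other direction, so we can remove one row.

We then have symmetric pure states on $mL_2$ and on $m(L_2-1)$ sites. Hence $mc=0$, and the choice of $m$ gives $c=0$.

## 3 Setting and main results

**Hamiltonians.** Fix $q,R,J$, and $\kappa$. Let $\Lambda=\mathbb Z_{L_1}\times\mathbb Z_{L_2}$, with $L=\min(L_1,L_2)$ and $\max(L_1,L_2)\le\kappa L$. Each site, which may stand for a whole unit cell, carries $\mathbb C^q$. Distances $d(\cdot,\cdot)$ are in the sup norm, and $X^{+\ell}$ is the set of sites within distance $\ell$ of $X$. We consider
$$H=\sum_{x\in\Lambda}h_x,\tag{3.1}$$
where the $h_x$ are the translates of one self-adjoint operator, $h_x$ is supported in $\{x\}^{+R}$, and $\|h_x\|\le J$.

**On-site symmetry.** Let $G$ be a group and $\mathfrak p:G\to\{1,-1\}$ a homomorphism. Let $v(g)$ be operators on $\mathbb C^q$, unitary or antiunitary according to $\mathfrak p(g)$, with $v(g)v(g')=\varphi(g,g')v(gg')$. Write $c\in H^2(G,\mathrm U(1)_{\mathfrak p})$ for the class of $\varphi$. Taking determinants shows that $qc=0$. We call $H$ $G$-invariant if it commutes with every $\bigotimes_xv(g)$.

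**Theorem 3.** *Let $c\ne0$. For every $\Delta>0$ there is $L_0$ such that every $G$-invariant Hamiltonian (3.1) with $L\ge L_0$ has $E_1-E_0<\Delta$.*

**Fractional filling.** Fix a self-adjoint operator $\hat n$ on $\mathbb C^q$ with integer spectrum.

**Theorem 4.** *Let $\nu\notin\mathbb Z$. For every $\Delta>0$ there is $L_0$ with the following property. If $L\ge L_0$, if $H$ commutes with $\sum_x\hat n_x$, and if $H$ has a ground state of total charge $\nu L_1L_2$, then $E_1-E_0<\Delta$.*

**Results that we use.** We write $S(\cdot)$, $S(\cdot|\cdot)$, and $I(\cdot:\cdot|\cdot)$ for the entropy, conditional entropy, and conditional mutual information. Unions are often written by juxtaposition. The letter $K$ denotes constants depending only on $q,R,J,\kappa,\Delta$.

**Theorem 5** ([OAI, Theorem 1.1]). *Consider a finite induced subgraph of $\mathbb Z^2$ with local dimension $q$. Let $H=\sum_Xh_X$, with one term of norm at most $J$ for each set $X$ of graph diameter at most $R$. If $H$ has a unique ground state and a gap at least $\Delta$, then $S(A)\le C(q,R,J,\Delta)|\partial A|$ for every set $A$, where $\partial A$ is the set of edges between $A$ and its complement.*

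We also use the Lieb-Robinson bound, exponential clustering [HK, NS1], and the following facts about states $\alpha,\beta$.

* Strong subadditivity gives $S(Q|AB)\le S(Q|A)$ and $S(Q|A)+S(Q|D)\ge0$ for disjoint systems.
* The fidelity $\mathrm{Fid}(\alpha,\beta)=\|\sqrt\alpha\sqrt\beta\|_1$ is the maximal overlap of purifications (Uhlmann's theorem). It satisfies $\mathrm{Fid}\ge\mathrm{Tr}\sqrt\alpha\sqrt\beta\ge1-\frac12\|\alpha-\beta\|_1\ge1-\sqrt{1-\mathrm{Fid}^2}$, and $\mathrm{Fid}(\alpha_{AC},\alpha_A\otimes\alpha_C)\ge e^{-I(A:C)/2}$.
* The values of $S(Q|A)$ in $\alpha$ and $\beta$ differ by at most $K|Q|\,\|\alpha-\beta\|_1^{1/2}$, whatever the size of $A$ [AF].
* There is a *recovery channel* $\mathcal R$ from $B$ to $QB$ with the following property. For every measurement, the relative entropy of the outcomes in $\alpha_{QBF}$ with respect to those in $\mathcal R(\alpha_{BF})$ is at most $I(Q:F|B)$ [SBT]. In particular the two states are close when $I(Q:F|B)$ is small [FR].

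## 4 States on smaller tori and the proofs of the theorems

From now on we suppose that we are given a sequence of Hamiltonians (3.1) with $L\to\infty$, each with a unique ground state $\Omega$ and a gap at least $\Delta$. The state $\Omega$ is translation invariant, and its restrictions are denoted by $\rho_X$. We pass to subsequences freely.

The sign $\approx$ means that the difference tends to zero, in norm for vectors and in trace norm for states. "Bounded below" means bounded below by a positive number independent of $L$, and $a\ll b$ means $a/b\to0$. We put
$$\ell_0=\lfloor L^{0.9}\rfloor,\qquad \ell_1=\lfloor L^{0.95}\rfloor .$$

**Entropy estimates.** The following quantity is the one that is assumed to vanish in the entanglement bootstrap program [SKK].

**Definition 6.** A *block* $\mathcal N$ is a rectangle divided into $3\times3$ rectangular cells, with central cell $Q$. Its *defect* is the maximum of $S(Q|B)+S(Q|D)$ over all partitions of the eight outer cells into $B$ and $D$.

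Let $Q,A,F$ be disjoint, with $A\cap\mathcal N=B$ and $F\cap\mathcal N=\emptyset$. In any state, strong subadditivity gives
$$I(Q:F|A)\le S(Q|B)+S(Q|D).\tag{4.1}$$

**Lemma 7.** *Along a subsequence the following hold.*

(a) *There is a constant $\gamma_*$ such that, in $\Omega$, every block whose cells have sides between $\ell_0$ and $L/10$ has defect at most $\gamma_*$.*

(b) *Uniformly over sets with $d(A,C)>\ell_0$, one has $\|\rho_{AC}-\rho_A\otimes\rho_C\|_1=O(L^{-\infty})$.*

Suppose that a state $\chi$ of some other system satisfies $\chi\approx\Omega$ on a copy of $X^{+\ell_0}$. By Uhlmann's theorem, $\chi$ is obtained from $\Omega$, up to $o(1)$, by a channel acting outside $X^{+\ell_0}$. Thus (b) gives
$$\chi_{XF}\approx\rho_X\otimes\chi_F\quad\text{for every system $F$ disjoint from }X^{+\ell_0}.\tag{4.2}$$
In particular, let $\chi$ be a vector and apply a uniformly bounded operator on $F$. If the result has norm bounded below, then after normalization it still agrees with $\Omega$ on $X$.

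**Definition 8.** A *cover* of a discrete circle is a pair of arcs whose union is the circle and which overlap in two intervals of length $\gg\ell_0$. A state is *locally $\Omega$ on a band* $I\times\mathbb Z_n$, with $I$ an interval, if it is $\approx\Omega$ on $I\times Y_1$ and on $I\times Y_2$ for some cover $Y_1,Y_2$. It is *locally $\Omega$ on a torus* if it is $\approx\Omega$ on the four rectangles $X_a\times Y_b$ given by covers of the two circles.

Here a rectangle is compared with a congruent rectangle in $\Lambda$. Bands may be vertical or horizontal, and ancillas of any finite dimension are allowed.

**Removing layers.** In the next lemma a layer will be either a column or a row.

**Lemma 9.** *Let $\phi$ be a translation invariant pure state on a ring of $n\ge j+8\ell$ layers. Suppose that each interval $X$ of at most $j+3\ell$ layers is in a product state with the complement of $X^{+\ell}$, up to $o(1)$. Then there is a pure state $\phi'$ on a ring of $n-j$ layers, divided into consecutive intervals $B_1,A,B_2,C$ with $|B_1|=|B_2|=\ell$ and $|A|=3\ell$, with the following properties.*

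(i) *On the complement of $B_1$, and on the complement of $B_2$, the state $\phi'$ is $\approx$ the restriction of $\phi$ to an interval of the same length.*

(ii) *Every state, pure or mixed, with property (i) is $\approx\phi'$.*

(iii) *There is a contraction $U$ from $B_1$ to $\ell+j$ layers with $U\phi'\approx\phi$.*

*If the hypothesis holds with error $O(L^{-\infty})$, so does (i), and the other statements hold to the same accuracy.*

Suppose that a group acts identically on each layer and leaves the state $\phi$ invariant. We may take the group to be compact, by passing to the closure of its action. The group average of $\phi'$ satisfies (i), so by (ii) it has a simple eigenvalue close to 1. Replacing $\phi'$ by the corresponding eigenvector, we may assume that $\phi'$ is exactly invariant up to phases.

Given a positive integer $M$, choose $k\in\{2,\dots,M+1\}$ with $k\equiv L_1$ modulo $M$. We may assume that $k$ is independent of $L$. Let $m$ be the largest integer with $m\equiv1$ modulo $M$ and $km\le L_1$. Then
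$$L_1=km+t,\qquad 0\le t<kM,\qquad M\text{ divides }t.\tag{4.3}$$
By Lemma 7(b) we can apply Lemma 9 to the columns of $\Omega$, with $j=L_1-m$ and $\ell=\ell_1$. We denote the resulting state on $\mathbb Z_m\times\mathbb Z_{L_2}$ by $\psi$. It is locally $\Omega$ with error $O(L^{-\infty})$. It is invariant under vertical translations and under all on-site symmetries of $\Omega$.

The next lemma is the heart of the paper.

**Lemma 10.** *There is an integer $N$, depending only on $\gamma_*$, such that the following holds whenever $N!$ divides $M$. No sequence of unit vectors that is locally $\Omega$ on $\mathbb Z_m\times\mathbb Z_{L_2}$, with any ancilla, is annihilated by $|\psi\rangle\langle\psi|\otimes1$.*

**Lemma 11.** *For such $M$ there is $\ell$ with $\ell_0\ll\ell\le L/100$ such that, in $\psi$, each horizontal band $X$ of height at most $5\ell$ is in a product state with the complement of $X^{+\ell}$, up to $o(1)$.*

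We prove Lemmas 9, 10, and 11 in Section 5, and Lemma 7 in Appendix A.

**Proof of the theorems.** If Theorem 3 fails, there is a sequence as above in which $\Omega$ is $G$-invariant. Take $M=q\,N!$. By Lemma 11 we can apply Lemma 9 to the rows of $\psi$ with $j=1$. We get a $G$-invariant pure state $\psi'$ on $\mathbb Z_m\times\mathbb Z_{L_2-1}$, which is again locally $\Omega$.

If $n$ sites carry a vector that is invariant up to phases, these phases trivialize $\varphi^n$, so $nc=0$. Thus $mL_2c=0=m(L_2-1)c$, and $mc=0$. Since $m\equiv1$ modulo $q$ and $qc=0$, we find $c=0$, a contradiction.

Theorem 4 is deduced from the same two states $\psi,\psi'$ in Appendix B. ∎

**Proof of the corollaries.** A half-odd-integer spin has $c\neq0$ for both symmetries in Corollary 1 [OTT, Section 3]. Corollary 2 is Theorem 4 with $\hat n=S-S^{(3)}$. ∎

## 5 Proof of Lemmas

**Proof of Lemma 9.** Let $X$ be an interval as in the hypothesis. By Uhlmann's theorem, an isometry on $X^{+\ell}\setminus X$ turns $\phi$ approximately into a product of a purification of $X$ and a purification of the complement of $X^{+\ell}$. Apply this isometry, replace the first factor by a fresh copy, and undo the isometry. This defines a channel $\mathcal C_X$ on $X^{+\ell}$, as in [FHKK].

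The channel ignores its input on $X$, and $\mathcal C_X(\phi)\approx\phi$. Since $\phi$ is pure, $\mathcal C_X$ approximately fixes every state that is $\approx\phi$ on $X^{+\ell}$. This gives the following principle.

(∗) *Two states that are $\approx\phi$ on $X^{+\ell}$, and are $\approx$ each other on the complement of $X$, are $\approx$ each other.*

Now divide the original ring in two ways, as $B_1A\hat B_2C$ and as $\hat B_1AB_2C$, with $|\hat B_i|=\ell+j$. The interval $C$ is the same in both, and $A$ is shifted by $j$. Write $\phi^{(1)},\phi^{(2)}$ for $\phi$ in the two labelings. Both restrict to $\approx\phi_A\otimes\phi_C$ on $AC$. Hence there is a unitary $W:B_1\hat B_2\to\hat B_1B_2$ with $W\phi^{(1)}\approx\phi^{(2)}$.

Define a channel from $B_1$ to $\hat B_1$ as follows: adjoin an ancilla in the state $\phi_{\hat B_2}$, apply $W$, and discard $B_2$. Since $\hat B_2$ is decoupled from the complement of its neighborhood, this channel takes $\phi^{(1)}$ to a state that is $\approx\phi^{(2)}$ outside $B_2^{+\ell}$. Define a channel from $\hat B_2$ to $B_2$ in the same way. After both channels, the state is $\approx\phi^{(2)}$ outside $B_2^{+\ell}$ and also outside $\hat B_1^{+\ell}$. By (∗) with $X=B_2^{+\ell}$, it is $\approx\phi^{(2)}$.

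Isometric dilations $V_1,V_2$ of the two channels therefore satisfy $V_1V_2\phi^{(1)}\approx\phi^{(2)}\otimes e$ for some unit vector $e$. The inputs $B_1$ and $\hat B_2$ are in an approximate product state, so $e\approx e_1\otimes e_2$. The contractions $U_i=\langle e_i|V_i$ then satisfy $U_1U_2\phi^{(1)}\approx\phi^{(2)}$.

Let $\phi'$ be the normalization of $U_2\phi^{(1)}\approx U_1^*\phi^{(2)}$. A contraction that almost preserves the norm of a vector almost preserves its restriction to the other systems. This gives (i), and (iii) holds with $U=U_1$. Statement (ii) is (∗) with $X=B_2$. Every error above is bounded by a constant times a fixed power of the error in the hypothesis. ∎

### Three auxiliary lemmas

We first approximate $P_\Omega=|\Omega\rangle\langle\Omega|$ by a shallow circuit of contractions. We use Kitaev's filtered terms [K], their absolute values as in [OAI], and the argument of [AAV].

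Let $r=\lceil\log^3L\rceil$. Evolve $h_x-\langle\Omega,h_x\Omega\rangle$ with the terms of $H$ supported in $\{x\}^{+r}$, and average over time against a centered Gaussian of standard deviation $\log L$. Call the result $\tilde h_x$. The Lieb-Robinson bound and the gap give
$$\tilde h_x\Omega=O(L^{-\infty}),\qquad\sum_x\tilde h_x=H-E_0+O(L^{-\infty}).$$
So the operators $k_x=|\tilde h_x|/2J$ satisfy
$$0\le k_x\le1,\qquad k_x\Omega=O(L^{-\infty}),\qquad\sum_xk_x\ge\frac{\Delta}{2J}(1-P_\Omega)-O(L^{-\infty}).\tag{5.1}$$
They are translates of each other, so they make sense on any torus with sides $\gg r$.

Put $p=(4r+1)^2$. A *circuit* is a product of at most $p^4$ layers, each consisting of gates $1-k_x$ with disjoint supports. Each gate overlaps fewer than $p$ others. We can therefore color the gates with $p$ colors so that overlapping gates have different colors, and any such coloring of some of the gates extends to all. A *sweep* applies all gates once, in order of color. A *filter* $\Phi$ is the $p^3$-th power of a sweep.

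Given a set $Z$, call a gate of a circuit *downstream* of $Z$ if it meets $Z$ or meets an earlier downstream gate. The circuit factors as $T\Phi'$, where $T$ consists of the downstream gates. The factor $\Phi'$ avoids $Z$, and $T$ is supported within distance $2rp^4\ll\ell_0$ of $Z$.

**Lemma 12.** (a) *On $\Lambda$, one has $\|\Phi-P_\Omega\|\to0$, uniformly in the coloring.*

(b) *If a vector $\xi$ is locally $\Omega$ on a band or a torus, then $T\xi\approx\xi$ for every circuit $T$ supported there.*

*Proof.* Let a sweep take $\zeta$ to $\zeta'$, and let $\zeta_y$ be the vector just before the gate at $y$ acts. Gates commuting with $k_x$ do not increase $\|k_x^{1/2}\,\cdot\,\|$, and the gate at $y$ increases it by at most $\|k_y\zeta_y\|$. Hence $\|k_x^{1/2}\zeta'\|\le\sum_y\|k_y^{1/2}\zeta_y\|$, where the sum is over $d(x,y)\le2r$. The gate at $y$ lowers the squared norm by at least $\|k_y^{1/2}\zeta_y\|^2$. Therefore
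$$\Big\langle\zeta',\sum_xk_x\zeta'\Big\rangle\le p^2\big(\|\zeta\|^2-\|\zeta'\|^2\big).\tag{5.2}$$
Up to $O(L^{-\infty})$, the sweep and its adjoint fix $\Omega$. By (5.1) and (5.2), its squared norm on $\Omega^\perp$ is at most $(1+\Delta/2Jp^2)^{-1}$, to the same accuracy. This proves (a).

For (b), factor the circuit using the gates downstream of the complement of one arc of a cover. This writes it as a product of two circuits, or four on a torus, each supported in a rectangle on which $\xi\approx\Omega$. Each factor fixes $\Omega$ up to $O(L^{-\infty})$, and hence approximately fixes $\xi$. ∎

An *effect* is an operator $0\le\mathcal E\le1$. We write $\alpha\lhd\beta$ if, along every subsequence, effects with $\beta(\mathcal E)\to0$ also have $\alpha(\mathcal E)\to0$. This relation is transitive.

**Lemma 13.** *There is $\delta>0$, depending only on $\gamma_*$, with the following property. Let $A$ be a band of width between $\ell_0$ and $L/10$, let $\chi$ be locally $\Omega$ on $A^{+\ell_0}$, and let $F$ be any system disjoint from $A^{+\ell_0}$. There is a state $\sigma$ on $A$, depending only on $\Omega$, the width, and the cover, such that for large $L$*
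$$\chi_{AF}\lhd\sigma\otimes\chi_F,\qquad\mathrm{Tr}\sqrt{\chi_{AF}}\sqrt{\sigma\otimes\chi_F}\ge\delta.\tag{5.3}$$
*If $\chi$ is locally $\Omega$ with error $O(L^{-\infty})$, then also $I(A:F)\le2\gamma_*+o(1)$ in $\chi$.*

*Proof.* In the middle of each of the two overlaps of the cover, cut out of $A$ a piece $Q_i$ of full width and of length $\ell_0$. What remains is a pair of rectangles $R_1,R_2$. By (4.2),
$$\chi_{R_1R_2F}\approx\rho_{R_1}\otimes\rho_{R_2}\otimes\chi_F.\tag{5.4}$$
The sets $\mathcal N_i=Q_i^{+\ell_0}$ are disjoint blocks on which $\chi\approx\Omega$. The last assertion now follows from (5.4), two uses of (4.1), and Lemma 7(a).

Let $B_i=(\mathcal N_i\cap A)\setminus Q_i$. In $\Omega$ we have $I(Q_i:\Lambda\setminus\mathcal N_i|B_i)\le\gamma_*$. Let $\mathcal R_i$ be the corresponding recovery channel from $B_i$ to $B_iQ_i$. If an effect has probability $s$ in the recovered state, its probability in $\Omega$ is at most
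$$f(s)=\min\Big\{1,\frac{\gamma_*+\log2}{\log(1/s)}\Big\}.$$
The same bound holds in $\chi$ up to $o(1)$, since $\chi$ is obtained approximately from $\Omega$ by a channel outside $\mathcal N_i$.

Apply this for $i=1$ and then for $i=2$, and use (5.4). With $\sigma=\mathcal R_1\mathcal R_2(\rho_{R_1}\otimes\rho_{R_2})$ we obtain, uniformly in $\mathcal E$,
$$\chi_{AF}(\mathcal E)\le f\big(f((\sigma\otimes\chi_F)(\mathcal E))\big)+o(1).$$
This gives the first part of (5.3). It also gives
$$1-\tfrac12\|\chi_{AF}-\sigma\otimes\chi_F\|_1\ge\min_{0\le s\le1}\big[1-f(f(s))+s\big]-o(1).$$
The minimum is positive, and we take $\delta$ to be half of it. ∎

Uhlmann's theorem repairs two cuts at the same time. The next lemma repairs just one of them, with a probability that is bounded below.

**Lemma 14.** *Let $\theta$ and $\theta'$ be unit vectors on $B_1AB_2C$ and $B_1'AB_2'C$, where $B_1B_2$ and $B_1'B_2'$ have the same dimension. Let $Y$ be a subsystem of $AC$. Suppose that*

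* *$\mathrm{Fid}(\theta_{AC},\theta'_{AC})$ is bounded below;*
* *$T$ is a contraction on $B_1'Y$ with $T\theta'\approx\theta'$;*
* *$\theta_{B_2B_1Y}\lhd\sigma\otimes\theta_{B_1Y}$ for some state $\sigma$ on $B_2$.*

*Then there is an isometry $V$ from $B_1$ to $B_1'$ and an ancilla such that $\|TV\theta\|$ is bounded below.*

*Proof.* Choose a unitary $W:B_1B_2\to B_1'B_2'$ with $|\langle\theta',W\theta\rangle|$ bounded below. Since $T^*\theta'\approx\theta'$, the effect $\mathcal E=W^*T^*TW$ on $B_2B_1Y$ has expectation bounded below in $\theta$. The same is then true in $\sigma\otimes\theta_{B_1Y}$.

Let $V$ adjoin a purification of $\sigma$, and apply $W$ to $B_1$ and the adjoined copy of $B_2$. Then $\|TV\theta\|^2=(\sigma\otimes\theta_{B_1Y})(\mathcal E)$. ∎

### Proof of Lemma 10

Take $N=\lceil2/\delta^2\rceil$, and let $\xi$ be locally $\Omega$ on $\mathbb Z_m\times\mathbb Z_{L_2}$. Let $U$ be the contraction with $U\psi\approx\Omega$ from Lemma 9(iii), and let $Z$ be the $\ell_0$-neighborhood of the columns on which it acts. By Lemma 9(i), $\psi\approx\Omega$ on $Z$.

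Choose vertical bands of width $10\ell_0$, numbered $0,1,\dots,NkM$. Place them inside one arc of the cover of $\mathbb Z_m$ for $\xi$, at distance at least $3\ell_0$ from each other, from $Z$, and from the ends of the arc. There is room because $m\gg\ell_1$.

We shall turn $\xi^{\otimes k}$ into a vector on $\Lambda$ by acting in these bands. Whenever we create a strip $B_1'$, we fix a coloring of the gates near it. We then let $T$ be the part of a filter that is downstream of $B_1'$; it depends only on this local coloring.

*Step 1: joining the copies.* In the middle of band 0 take consecutive strips $B_1,A,B_2$ of widths $\ell_0,2\ell_0,\ell_0$. Let $C$ be everything else, including the ancilla, and put $\alpha=\xi_{AC}$.

Regard $\sqrt\alpha$ as a unit vector in the tensor product of the Hilbert-Schmidt spaces of $A$ and $C$. This is the canonical purification used in [DF]. Let $\tau$ be its reduced state on the first factor. By (5.3) the vector has overlap at least $\delta$ with a product vector, so $\|\tau\|\ge\delta^2$. If $\pi$ permutes the $k$ copies of $A$ cyclically, then
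$$\mathrm{Fid}(\alpha^{\otimes k},\pi\alpha^{\otimes k}\pi^*)\ge\mathrm{Tr}\big[\sqrt\alpha^{\otimes k}\pi\sqrt\alpha^{\otimes k}\pi^*\big]=\mathrm{Tr}\,\tau^k\ge\delta^{2k}.$$

Apply Lemma 14 to $\theta=\pi\xi^{\otimes k}$ and $\theta'=\xi^{\otimes k}$. Here each system stands for its $k$ copies, $B_i'=B_i$, $Y=B_1^{+\ell_0}\setminus B_1$, and $T$ is the product of the $k$ downstream circuits. The second hypothesis is Lemma 12(b). The third is Lemma 13 for the band $B_2$, applied to one copy at a time.

We read $\pi$ as a relabeling that attaches $B_1$ in each copy to $A$ in the next copy. The $k$ tori then form a single $km\times L_2$ torus with $k$ seams. We have obtained a contraction $\Gamma_0=T_0V_0$, acting near the seams, such that $\|\Gamma_0\xi^{\otimes k}\|$ is bounded below.

*Step 2: inserting columns.* Suppose that $\Gamma_0,\dots,\Gamma_{s-1}$ have been constructed, that they act in the bands with the same numbers, and that $\Gamma_{s-1}\cdots\Gamma_0\xi^{\otimes k}$ has norm bounded below. Let $\zeta$ be its normalization. By (4.2), $\zeta$ is locally $\Omega$ on band $s$ of the first copy.

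Take a strip $A_0$ of width $2\ell_0$ in the middle of this band, and let $A_i$ be its shift by $i$ columns to the right, for $0\le i\le N$. Let $C$ be everything outside $(A_0\cup A_N)^{+\ell_0}$. Identify the strips $A_i$ by translation.

By (5.3), the $N+1$ unit vectors $\sqrt{\zeta_{A_iC}}$ all have inner product at least $\delta$ with the same unit vector $\sqrt{\sigma\otimes\zeta_C}$. Their sum therefore has squared norm at least $(N+1)^2\delta^2$. It follows that for some $i<i'$,
$$\mathrm{Fid}(\zeta_{A_iC},\zeta_{A_{i'}C})\ge\delta^2-\frac1{N+1}\ge\frac{\delta^2}2 .$$

Let $\theta$ and $\theta'$ be $\zeta$ with the labelings $B_1A_iB_2C$ and $B_1'A_{i'}B_2'C$. The strip $B_1'$ is wider than $B_1$ by $j_s=i'-i\in\{1,\dots,N\}$ columns. Lemma 14 applies as before. It gives $\Gamma_s=T_sV_s$, which inserts $j_s$ columns, with $\|\Gamma_s\zeta\|$ bounded below.

*Step 3: reaching the length $L_1$.* After $NkM$ steps, some value $j$ has occurred at least $kM$ times among the $j_s$. By (4.3), $j$ divides $t$, and $t/j<kM$. Keep $\Gamma_0$ and exactly $t/j$ of the $\Gamma_s$ with $j_s=j$, and omit the others. The $\Gamma_s$ are contractions on disjoint systems, so omitting some cannot decrease the norm.

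With products running over the indices that we kept, the unit vector
$$\Xi=\prod_sV_s\;\xi^{\otimes k}$$
lives on a torus of length $km+t=L_1$ and an ancilla. Moreover $\|\prod_sT_s\,\Xi\|$ is bounded below.

Extend the local colorings to all of $\Lambda$. The resulting filter factors as $\Phi=(\prod_sT_s)\Phi'$, where $\Phi'$ avoids all the new strips. Thus $\Phi'$ commutes with the $V_s$ and is a tensor product of circuits on the $k$ original tori. Lemma 12(b) gives $\Phi'\Xi\approx\Xi$. By Lemma 12(a), $\|P_\Omega\Xi\|$ is bounded below.

The slab $Z$ has not been touched. Hence $\mathrm{Fid}(\xi_Z,\psi_Z)$ is bounded below.

*Step 4: the overlap with $\psi$.* Factor a filter on $\Lambda$ as $T\Phi'$, now with $T$ downstream of the columns produced by $U$. The effect $\mathcal E=U^*T^*TU$ is supported in $Z$, and $\psi(\mathcal E)\to1$. By Step 3, $\xi(\mathcal E)=\|TU\xi\|^2$ is bounded below.

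Lemma 12 gives $TU\xi\approx T\Phi'U\xi\approx P_\Omega U\xi$. Since $U^*\Omega\approx\psi$, the norm of $(|\psi\rangle\langle\psi|\otimes1)\xi$ is bounded below. ∎

### Proof of Lemma 11

All entropies in this proof refer to $\psi$.

*Step 1: choice of scale.* Let $S_a$ be the entropy of $a$ consecutive rows. It is concave in $a$, and $S_a=S_{L_2-a}$, so it is nondecreasing for $a\le L_2/2$.

Let $A$ consist of $b=\lfloor L/10\rfloor$ rows, and let $F$ be the complement of $A^{+\ell_0}$. Lemma 13, purity, and subadditivity give
$$2\gamma_*+o(1)\ge I(A:F)\ge S_b+S_{b+2\ell_0}-2S_{\ell_0}.$$
So $S_b-S_{\ell_0}$ is bounded. The number of scales $100^i\ell_1$ below $b$ diverges. One of them, call it $\lambda$, therefore satisfies $100\lambda\le b$ and
$$S_{100\lambda}-S_\lambda\to0.\tag{5.5}$$

We measure heights in units of $\lambda$. Fix an integer $a$ with $2\le a\le10$. Let $A=[-a,a]$, and let $C$ be the complement of $[-a-1,a+1]$. It suffices to show that $\alpha=\psi_{AC}$ and $\beta=\psi_A\otimes\psi_C$ satisfy $\alpha\approx\beta$. The lemma then follows with $\ell=4\lambda$.

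*Step 2: the correlations can be read on either side.* Let $A_+=[a-1,a]$ and $C_+=[a+1,a+2]$, and let $A_-,C_-$ be their mirror images. By purity and (5.5),
$$I(A:C)=I([-a-1,-a]:[a,a+1])+o(1)\le I([-a-1,a-1]:[a,a+1])+o(1).$$
We remove $Q=[-a-1,a-2]$ from the first argument. As in (4.1), this lowers the mutual information by at most
$$S(Q|[a-2,a-1])+S(Q|[-a-2,-a-1]),$$
which tends to zero by (5.5). Translation invariance now gives $I(A:C)-I(A_\pm:C_\pm)\to0$.

This difference equals $I(A\setminus A_\pm:C|A_\pm)+I(A_\pm:C\setminus C_\pm|C_\pm)$. So there is a product $\mathcal R_\pm$ of two recovery channels, $A_\pm\to A$ and $C_\pm\to C$, that approximately recovers $\alpha$ from its restriction to $A_\pm C_\pm$. Being a product, it also approximately recovers $\beta$.

*Step 3: an operator that can be moved.* Let $X$ minimize
$$\mathcal Q(X)=\alpha(X^2)+\beta((1-X)^2)$$
over self-adjoint operators on $AC$. Truncating the spectrum shows that we can take $0\le X\le1$. The minimizer satisfies
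$$X(\alpha+\beta)+(\alpha+\beta)X=2\beta,\qquad\mathcal Q(X')-\mathcal Q(X)=(\alpha+\beta)\big((X'-X)^2\big).\tag{5.6}$$

The operators $X_\pm=\mathcal R_\pm^*(X)$ are supported on $A_\pm C_\pm$. By the Kadison-Schwarz inequality, $\mathcal Q(X_\pm)\le\mathcal Q(X)+o(1)$. Hence (5.6) gives
$$X_+\psi\approx X\psi\approx X_-\psi,\qquad X_+(\psi\otimes\psi)\approx X(\psi\otimes\psi)\approx X_-(\psi\otimes\psi).\tag{5.7}$$
In the second relation $A$ belongs to the first copy and $C$ to the second.

*Step 4: such an operator acts as a scalar.* Suppose that $O_+(\psi\otimes e)\approx O_-(\psi\otimes e)$, where the contractions $O_\pm$ act on the rows $\pm[1,12]$ and on an ancilla. The component orthogonal to $\psi$ is approximately $(O_\pm-\langle\psi|O_\pm|\psi\rangle)(\psi\otimes e)$ for either sign, where $\langle\psi|O_\pm|\psi\rangle$ acts on the ancilla.

Suppose that the norm of this component is bounded below along a subsequence, and normalize it. Take the vertical arcs
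$$Y_1=\Big[-\frac12,\ \frac{L_2}{2\lambda}+1\Big],\qquad Y_2=-Y_1.$$
Take the horizontal arcs to be those for $\psi$, shortened by $\ell_0$ at each end. Apply (4.2), using $O_-$ on $Y_1$ and $O_+$ on $Y_2$. This shows that the normalized component is locally $\Omega$, which contradicts Lemma 10. So the component tends to zero.

We apply this to the first relation in (5.7), and to each copy in the second. We get $X\alpha\approx x\alpha$ and $X\beta\approx y\beta$, where $x=\alpha(X)$ and $y=\beta(X)$. Then (5.6) gives $x\alpha\approx(1-y)\beta$, and taking traces gives $x-(1-y)\to0$.

Finally, $x+(1-y)\ge1-\frac12\|\alpha-\beta\|_1$. This is bounded below, because $I(A:C)\le2\gamma_*+o(1)$ by Lemma 13. Therefore $\alpha\approx\beta$. ∎

## 6 Discussion

We have extended the theorem of [OTT] for translation invariant chains to two-dimensional tori, for every on-site symmetry and with no arithmetic condition on the sides. Symmetry enters only at the end of the argument. Lemmas 7 and 9–11 are statements about arbitrary translation invariant unique gapped ground states.

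The area law is used only through (A.1) below, for regions of fixed size. Our proofs therefore show, independently of [OAI], that a sequence of unique gapped ground states obeying (A.1) must have $c=0$, and cannot have a fixed fractional filling.

Several questions remain open. The argument gives no rate at which the gap closes, whereas [H1, NS2] obtain $O(\log L/L)$ under their hypotheses. We have not treated the constraints from reflections and rotations conjectured in [PWJZ]. In three dimensions one would need both an area law and a substitute for Lemma 7(a), whose proof uses that the corners of a planar region are points.

## Appendix A. Proof of Lemma 7

**The area law on the torus.** For every fixed finite $X\subset\mathbb Z^2$ and all large $L$,
$$S(X)\le K|\partial X|.\tag{A.1}$$
To see this, fold $\Lambda$ once in each direction onto a rectangle. Add decoupled polarized spins so that every site has dimension $q^4$. Theorem 5 then gives $S(XX')\le K|\partial X|$, where $X'$ consists of the three mirror images of $X$. Another choice of folding lines gives the same bound with a set $X''$ disjoint from $X'$. Strong subadditivity gives $S(X)\le S(XX')+S(XX'')$.

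**From weak to strong decoupling.** The gap upgrades a modest bound on mutual information to factorization. This principle appears in [OAI] and, in one dimension, in [H2]. We need a form that allows a buffer of varying width.

**Lemma 15.** *There is $\mu>0$ with the following property. Let $A\subset A'$ and $C\subset C'$, with $d(A',C')>2R$. Put $B=\Lambda\setminus A'C'$ and $z=\mathrm{Fid}(\rho_{A'C'},\rho_{A'}\otimes\rho_{C'})\ge e^{-I(A':C')/2}$. Then*
$$\|\rho_{AC}-\rho_A\otimes\rho_C\|_1\le\frac Kz\sum_{y\in B}e^{-\mu d(y,AC)}.$$

*Proof.* Let $\iota$ map operators on $A'C'$ to two copies of the system, placing $A'$ in the first copy and $C'$ in the second. Put $\Psi=\Omega\otimes\Omega$. Uhlmann's theorem gives an isometry $V$ with $\iota(O)V=VO$ for all $O$ on $A'C'$, and with $\langle\Psi,V\Omega\rangle=z$.

Let $O$ be supported on $AC$ with $\|O\|\le1$. Evolve $O$ with $H$, and $\iota(O)$ with $H\otimes1+1\otimes H$. The Lieb-Robinson bound compares each evolution with the one generated by the terms inside $A'C'$. This gives, for some constant $u$,
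$$\|\iota(O)(t)V-VO(t)\|\le Ke^{u|t|}\epsilon,\qquad\epsilon=\sum_{y\in B}e^{-d(y,AC)}.$$
Take the matrix element between $\Psi$ and $\Omega$, and average against a centered Gaussian of variance $s$. Both vectors are unique ground states with gap at least $\Delta$, so
$$z\,\big|(\rho_A\otimes\rho_C)(O)-\rho_{AC}(O)\big|\le2e^{-\Delta^2s/2}+Ke^{u^2s/2}\epsilon .$$
We may assume $\epsilon<1$. Choose $s$ with $e^{(u^2+\Delta^2)s/2}=1/\epsilon$. The right side is then at most $K\epsilon^\mu$, where $\mu=\Delta^2/(u^2+\Delta^2)$. Finally $\epsilon^\mu\le\sum_ye^{-\mu d(y,AC)}$, since $\mu<1$. ∎

**A first bound on the defect.** Pass to a subsequence along which $\Omega$ converges locally to a state $\omega$ on $\mathbb Z^2$. Let $\gamma(\ell)$ be the largest defect in $\Omega$ of a block whose cells have sides in $[\ell,2\ell]$. Define $\gamma_\omega(\ell)$ in the same way for $\omega$.

**Lemma 16.** *As $\ell\to\infty$, $\gamma_\omega(\ell)=o(\ell)$.*

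*Proof. Step 1: distant regions.* There is an integer $K_0$ such that, for large $\ell$ and every rectangle $X$ with sides at most $6\ell$,
$$I(X:F)\le1\ \text{ in $\omega$, for all finite $F$ with }d(X,F)\ge K_0\ell.\tag{A.2}$$
Indeed, let $A'=X^{+\ell}$ and take $L$ large. By (A.1) and Markov's inequality, $\rho_{A'}$ has weight at least $1-10^{-4}$ on a subspace of dimension at most $e^{K\ell}$. Let $C'$ be the set of sites at distance at least $(K_0-1)\ell$ from $X$. Apply exponential clustering to each matrix unit of the subspace. For $K_0$ large this gives $z\ge1/2$ in Lemma 15. That lemma and the continuity of conditional entropy give (A.2).

In the rest of the proof, entropies refer to $\omega$.

*Step 2: thin strips.* This step uses saturation of entropy over scales, in the spirit of [H2, BH]. Let $\Sigma$ be an infinite vertical strip of width $w$, and let $\Sigma_n$ consist of $n$ consecutive rows of it. Let $Z_u$ be the set of sites at distance more than $u$ from $\Sigma$. Conditioning on an infinite set means taking the infimum over its finite subsets. Put
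$$s(w)=\lim_n\frac{S(\Sigma_n)}n,\qquad s_u=\lim_n\frac{S(\Sigma_n|Z_u)}n .$$
Both limits are infima. The number $s_u$ is also the entropy of one row conditioned on $Z_u$ and all earlier rows. Hence any $n$ rows of $\Sigma$ have entropy at least $ns_u$ conditioned on $Z_u$.

As $u$ grows, $s_u$ increases to some $s_\infty\le s(w)$. We claim that $s_\infty=s(w)$.

Fix $\epsilon>0$. Choose $u$ with $s_u\ge s_\infty-\epsilon$, and then a large $n$ with $S(\Sigma_n|Z_u)\le n(s_\infty+\epsilon)$. Put $b=K_0+2$ and $u'=\max(u,K_0n)$. Divide $\Sigma_{tbn}$ into segments of $n$ rows, and let $\Sigma'$ consist of every $b$-th segment. Strong subadditivity and (A.2) give
$$\begin{aligned}S(\Sigma_{tbn}|Z_{u'})&\ge S(\Sigma'|Z_{u'})+S(\Sigma_{tbn}|Z_u)-S(\Sigma'|Z_u)\\&\ge t(ns(w)-1)+tbn(s_\infty-\epsilon)-tn(s_\infty+\epsilon).\end{aligned}$$
Divide by $tn$ and let $t\to\infty$. The left side tends to $bs_{u'}\le bs_\infty$. So $s(w)\le s_\infty+(b+1)\epsilon+1/n$, which proves the claim.

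Put $\tau_1=\frac12\sup_ws(w)$, which is finite by (A.1). Define $\tau_2$ likewise from horizontal strips. Let $\tilde S(P)$ be $S(P)$ minus $\tau_1$ times the length of the vertical boundary of $P$, minus $\tau_2$ times the length of its horizontal boundary. These boundary terms cancel in the defect. It therefore suffices to show that $\tilde S(P)=o(\ell)$, uniformly over unions $P$ of cells of a block.

*Step 3: lower bound.* Let $P$ be a union of cells of a $t\times t$ grid whose cells have sides between $\ell$ and $(K_0+6)\ell$. Then, uniformly in $t$ and $P$,
$$\tilde S(P)\ge-t^2o(\ell).\tag{A.3}$$
To prove this, choose widths $w_1,w_2$ and a distance $u$ for which the vertical and horizontal rates $s_u$ exceed $2\tau_1-\epsilon$ and $2\tau_2-\epsilon$. Let $P'=P+(w_1,w_2)$. Then
$$S(P\triangle P')\le S(P\setminus P')+S(P'\setminus P)\le2S(P).$$
Delete from $P\triangle P'$ a bounded neighborhood of each grid vertex, at an entropy cost $O(t^2)$. What remains consists of strips along the boundary edges of $P$. For the infinite strip along any one grid line, the pieces along all other lines lie in $Z_u$. The chain rule and Step 2 give $2\tilde S(P)\ge-\epsilon|\partial P|-O(t^2)$, which proves (A.3).

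*Step 4: upper bound.* If no bond joins $P_1\setminus P_2$ to $P_2\setminus P_1$, the boundary terms cancel in strong subadditivity. Thus
$$\tilde S(P_1\cup P_2)+\tilde S(P_1\cap P_2)\le\tilde S(P_1)+\tilde S(P_2).\tag{A.4}$$

Let $X$ be a rectangle with sides in $[\ell,6\ell]$. Form a $t\times t$ array of its translates with gaps $K_0\ell$. Let $P_1$ and $P_2$ be the unions of the $t$ horizontal and the $t$ vertical strips that span the array, so that $P_1\cap P_2$ is the array itself.

For fixed $\ell$, the definition of $\tau_1,\tau_2$ gives $\tilde S(P_i)\le o(t^2)$ as $t\to\infty$. By (A.2), $\tilde S(P_1\cap P_2)\ge t^2(\tilde S(X)-1)$. Applying (A.3) to $P_1\cup P_2$ in (A.4), we find $\tilde S(X)\le o(\ell)$.

For a general union $P$ of cells of a block, apply (A.4) and (A.3) to its first two rows and its last two rows. Then do the same with columns. This reduces the problem to subsets of a $2\times2$ array. Such a subset is a rectangle, a pair of diagonal cells, or a union of two overlapping dominoes. In the last two cases (A.4) applies once more. ∎

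**Regions that almost touch.** We fix a small number $\theta$ and a large integer $w_0$, to be chosen in this order. Put
$$w_j=2^jw_0,\qquad\theta_j=\min(\theta,2^{-j/4}),\qquad a_j=\lfloor\theta_jw_j\rfloor,\qquad\Theta_j=4\sum_{i<j}\theta_i .$$
We take $\theta$ so small that $\Theta_\infty\le1/50$. Note that $a_j\ge\theta w_j^{3/4}/2$.

Let $\mathcal V$ be a set of at most 16 points, and let $w_0\le\lambda\le L/10$. Put $\varrho(x)=\min(d(x,\mathcal V),\lambda)$, and let $n$ be the largest integer with $w_n\le\lambda$. Call two sets $A,C\subset\{\varrho\ge w_0\}$ *separated* if
$$d(x,y)\ge\tfrac15\max(\varrho(x),\varrho(y))\qquad\text{for all }x\in A,\ y\in C.$$

**Lemma 17.** *There is $\eta>0$, independent of $\theta$ and $w_0$, such that the following holds for $w_0$ large. Let $\lambda\le b\le\lambda^2$, and suppose that*
$$\gamma(a_j)\le\eta\,\theta_j^2a_j\quad(j<n),\qquad\gamma(a_n)\le\eta\,(a_n/b)^2a_n.\tag{A.5}$$
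*Then $I(A:C)\le1$ in $\Omega$ for all separated $A,C$ with $\operatorname{diam}A\le b$.*

*Proof.* We may add to $C$ all sites $y$ with $\varrho(y)=\lambda$ and $d(y,A)\ge\lambda$. Put
$$A_j=\{x:\varrho(x)\ge w_j,\ d(x,A)\le\Theta_j\varrho(x)\},$$
and define $C_j$ likewise. Then $A_0=A$, $C_0=C$, and $A_{n+1}=\emptyset$. We show by downward induction on $j$ that
$$I(A_j:C_j)\le I(A_{j+1}:C_{j+1})+Kw_j^6e^{-\mu a_j/8}.\tag{A.6}$$
For $w_0$ large, the error terms add up to at most 1.

Tile $\Lambda$ by a grid of cells with sides in $[a_j,2a_j]$. Let $A'$ be the union of the cells within distance $\theta_j\varrho(x)$ of some $x\in A_j$, and define $C'$ likewise. Since $\varrho$ is 1-Lipschitz, every $x\in A'$ satisfies $\varrho(x)\ge w_j/2$ and $d(x,A)\le\Theta_{j+1}\varrho(x)$, and similarly for $C'$. Separation then gives $d(A',C')\ge w_j/20>2a_j$. By (4.1), removing cells one by one from $A'$ or $C'$ lowers the mutual information by at most $\gamma(a_j)$ per cell.

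For $j<n$, remove the at most $K\theta_j^{-2}$ cells that meet $\{\varrho<w_{j+1}\}$. What remains lies in $A_{j+1}$ and $C_{j+1}$. For $j=n$, remove all cells of $A'$, of which there are at most $K(b/a_n)^2$. For $\eta$ small, (A.5) gives $I(A':C')\le1+\mu a_j/2$ in both cases.

A site $y\notin A'C'$ has distance at least $\frac12\theta_j\max(w_j,\varrho(y))$ from $A_jC_j$. For $s\ge1$, at most $Ks^4$ such sites have $\varrho(y)\le s$. For $s\ge\lambda$ this uses the enlargement of $C$ and the bound $b\le\lambda^2$. Lemma 15 now gives
$$\|\rho_{A_jC_j}-\rho_{A_j}\otimes\rho_{C_j}\|_1\le Kw_j^4e^{-\mu a_j/4}.$$

For $j=n$ we have $|A_n|\le Kw_n^4$, and (A.6) follows from the continuity of conditional entropy. For $j<n$, delete from $A_j$ and $C_j$ the at most $Kw_j^2$ sites with $\varrho<w_{j+1}$. The resulting change in mutual information is a combination of conditional entropies of the deleted sites, and it vanishes in a product state. Continuity again gives (A.6). ∎

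**Proof of Lemma 7.** Consider a block whose cells have sides between $\lambda$ and $L/10$. Let $\mathcal V$ be its 16 vertices, located at half-integer points. Suppose that (A.5) holds with some $b\le\lambda^2$ that bounds the diameter of the $\lambda$-neighborhood of the block. We claim that
$$\text{the defect of the block is at most }K_1w_0,\tag{A.7}$$
with $K_1$ independent of $\theta$ and $w_0$.

Let $\Lambda^\circ=\{\varrho\ge w_0\}$. Its complement, and the intersection of its complement with any union of cells, are disjoint unions of a bounded number of rectangles with sides at most $w_0$. By (A.1) they have entropy at most $Kw_0$. We write $\sim$ for equality up to $Kw_0$. Complementary subsets of $\Lambda^\circ$ have the same entropy in this sense.

For each edge $e$ of a cell, let $e_+$ and $e_-$ be the parts of the set
$$\{x\in\Lambda^\circ:d(x,e)\le\varrho(x)/4\}$$
on the two sides of $e$. A point $x$ of this set has distance at least $3\varrho(x)/4$ from every other edge. So the sets belonging to different edges are separated.

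Let $P$ be a union of cells, and put $X=P\cap\Lambda^\circ$ and $Y=\Lambda^\circ\setminus P$. For each boundary edge $e$ of $P$, let $e_+$ be the part inside $P$. Let $X'$ and $Y'$ be obtained from $X$ and $Y$ by deleting these sets $e_\pm$. The pairs $(X',Y)$, $(X,Y')$, and $(X',Y')$ are separated. Lemma 17 gives, with sums over the boundary edges,
$$S(X')+S(Y)\sim\sum_eS(e_+),\qquad S(X)+S(Y')\sim\sum_eS(e_-),$$
$$S(X')+S(Y')\sim\sum_eS(e_+e_-).$$
Since $S(X)\sim S(Y)\sim S(P)$, we obtain
$$2S(P)\sim\sum_eI(e_+:e_-).$$
A sum of edge weights cancels in $S(Q|B)+S(Q|D)$. This proves (A.7).

Put $\gamma_*=K_1w_0$. We show by induction on $\ell$ that $\gamma(\ell)\le\gamma_*$ for $w_0\le\ell\le L/20$. Take $\lambda=\ell$ and $b=8\ell$. For (A.5) it is enough that
$$\gamma(a_j)\le2^{-10}\eta\,\theta_j^2a_j\qquad(j\le n).\tag{A.8}$$
There are two cases.

* If $\theta_j<\theta$, then $w_0\le a_j<\ell$ and $\theta_j^2a_j\ge w_0/2\theta$. The induction hypothesis gives (A.8), provided that $\theta\le2^{-11}\eta/K_1$.
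* If $\theta_j=\theta$, then $\theta w_0/2\le a_j\le\theta^{-3}w_0$. Lemma 16 gives (A.8) when $w_0$, and then $L$, are large, since only finitely many block shapes are involved.

This completes the induction.

For a block as in (a), take $\lambda=\ell_0$ and $b=L$. The conditions (A.5) for $j<n$ follow from (A.8). The condition for $j=n$ holds because $a_n$ is at least of order $L^{0.675}$, so that $a_n^3/L^2\to\infty$. Thus (A.7) proves (a).

For (b), tile $\Lambda$ by cells with sides in $[a,2a]$, where $a=\lfloor\ell_0/20\rfloor$. Let $A'$ and $C'$ be the unions of the cells within distance $\ell_0/5$ of $A$ and of $C$. Removing the cells of $A'$ one at a time gives $I(A':C')\le K\gamma_*L^{0.2}\ll\ell_0$. Lemma 15 now proves (b). ∎

## Appendix B. Fractional filling

Suppose that Theorem 4 fails. Then $\nu$ is rational, say with denominator $b$. Averaging over U(1), we may assume that each $h_x$ conserves the charge. Construct $\psi$ and $\psi'$ as in Section 4, with $M=b\,N!$.

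Let $\Lambda'$ be the torus of either state. We claim that $\nu|\Lambda'|$ is an integer.

Define $\tilde n_x$ from $\hat n_x-\nu$ by the same time average that defined $\tilde h_x$. Since $\langle\Omega,\hat n_x\Omega\rangle=\nu$, we have $\tilde n_x\Omega=O(L^{-\infty})$. On $\Lambda'$, each $\tilde n_x$ commutes with the total charge $\hat N$. Charge conservation and the Lieb-Robinson bound give
$$\sum_{x\in\Lambda'}\tilde n_x=\hat N-\nu|\Lambda'|+O(L^{-\infty}).$$

Suppose that $\nu|\Lambda'|\notin\mathbb Z$. Using $|\tilde n_x|\ge\pm\tilde n_x$ in each charge sector, we get $\sum_x|\tilde n_x|\ge1/b-o(1)$. Build a filter on $\Lambda'$ with $|\tilde n_x|/\|\hat n-\nu\|$ in place of $k_x$. By (5.2) its norm tends to zero. On the other hand, the proof of Lemma 12(b) shows that it approximately fixes every vector that is locally $\Omega$. This contradiction proves the claim.

Thus $\nu mL_2$ and $\nu m(L_2-1)$ are integers, and so is $\nu m$. Since $m\equiv1$ modulo $b$, it follows that $\nu$ is an integer, a contradiction. ∎
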